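# The singularities of character schemes of oriented 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected semisimple group. We determine which schemes occur, Zariski locally, as $G$-character schemes of closed oriented 3-manifolds at good representations. They are exactly the critical loci of regular functions on smooth varieties over $\overline{\mathbb Q}$, and all of them occur for hyperbolic integral homology spheres. For $G=\mathrm{SL}_2$, their products with a line all occur for hyperbolic knots in $S^3$. This disproves the conjecture of Lê and Tran that character rings of knots are reduced. We also determine which plane curves are components of A-polynomials of knots.

## 1. Introduction

Throughout, $k=\overline{\mathbb Q}$, and $G$ is a nontrivial connected semisimple group over $k$ with Lie algebra $\mathfrak g$. The *character scheme* of a finitely generated group $\pi$ is $X_G(\pi)=\mathrm{Hom}(\pi,G)/\!/G$. For a manifold we write $X_G(M)=X_G(\pi_1M)$. Its base change to $\mathbb C$ is the moduli space of flat $G(\mathbb C)$-connections on $M$. A representation is *good* if its orbit is closed and its stabiliser is the centre of $G$. For $\mathrm{SL}_n$ this means irreducible.

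Ho, Wilkin and Wu [HWW] study when these spaces are smooth. They show that a good point is smooth if $H^2(M,\mathfrak g)=0$. On a closed oriented 3-manifold $H^2$ is dual to $H^1$, so this criterion applies only at infinitesimally rigid points. We determine what can happen at all the other good points.

A *germ* is a $k$-scheme of finite type with a closed point, up to isomorphism of Zariski neighbourhoods. It is determined by its local ring. A germ is *critical* if it is a germ of the scheme $\mathrm{Crit}(f)=\{df=0\}$, where $f$ is a regular function on a smooth $k$-variety.

### Previous results

* Kapovich and Millson [KM] realised every singularity over $\mathbb Q$, up to a smooth factor, in the $\mathrm{SL}_2$-character scheme of a closed 3-manifold. Their theorem does not provide orientable or hyperbolic manifolds, or homology spheres.
* Orientability imposes a restriction. By Pantev–Toën–Vaquié–Vezzosi [PTVV] and Brav–Bussi–Joyce [BBJ], germs at good points must then be critical. This excludes, for example, $k[x,y]/(x,y)^2$.
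* In the oriented case, particular examples were known. Boden, Herald and Kirk [BHK] found two homology spheres whose Chern–Simons function is not Morse–Bott. Heusener and Porti [HP] gave non-reduced examples. Detcherry [D] found double points at abelian characters of Seifert manifolds.
* For knots, components of large dimension are known; see [CPY]. Lê and Tran [LT, Conjecture 2] conjectured that the $\mathrm{SL}_2$-character scheme of every knot in $S^3$ is reduced. This holds for two-bridge knots, torus knots and $(-2,3,2n+1)$-pretzel knots [LT]. I know of no earlier counterexample.
* Cooper, Culler, Gillet, Long and Shalen [CCGLS] showed that the symbol $\{m,l\}\in K_2$ is torsion on each component of an A-polynomial. Borot and Eynard [BE, §2.8] asked whether, conversely, such curves come from 3-manifolds.

### New results

**Theorem A.** *For a germ $(X,p)$ the following are equivalent.*

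1. *It is critical.*
2. *It is the germ of $X_G(M)$ at a good representation, for some closed oriented 3-manifold $M$.*
3. *It is the germ of $X_G(M)$ at a Zariski dense representation, for some hyperbolic integral homology 3-sphere $M$.*

The new implication is (1)⇒(3). No smooth factor or étale cover is needed, and the critical point need not be isolated.

**Corollary.** *The following hold for character schemes $X_G(M)$ of hyperbolic integral homology spheres.*

* *The local rings at isolated good points are exactly the Milnor algebras of isolated critical points over $k$.*
* *Every germ of an irreducible variety over $k$ occurs as a germ of a reduced irreducible component.*

For instance, $k[x]/(x^r)$ occurs for every $r\ge1$. So the vanishing of obstructions up to any fixed order does not imply smoothness.

**Theorem B.** *For every critical germ $(X,p)$ there is a hyperbolic knot in $S^3$ whose $\mathrm{SL}_2$-character scheme has germ $(X\times\mathbb A^1,(p,0))$ at an irreducible character. In particular, components of every generic multiplicity occur, and the Lê–Tran conjecture is false.*

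**Theorem C.** *Let $Y$ be an irreducible curve in $\mathrm{Spec}\,k[m^{\pm1},l^{\pm1}]$. Then $Y$ is a component of the zero set of the A-polynomial of some knot in $S^3$ if and only if $\{m,l\}$ is torsion in $K_2(k(Y))$ and $Y$ is not one of the lines $m=\pm1$. The knot can be chosen hyperbolic.*

For example, $m+l-1$ divides the A-polynomial of a hyperbolic knot. We make no claims about compact structure groups or about points that are not good.

### Idea of the proof

Let $A$ be the local ring of $\mathrm{Crit}(f)$. The identity $df=\sum\partial_if\,dx_i$ gives a relation in $K_2$ of a square-zero extension $B$ of $A$ (§3). This relation says that certain tori with flat $G(B)$-bundles bound a 3-manifold. Over $A$ the tori can be filled in, which gives a closed manifold $M$ and a map $\mathrm{Spec}\,A\to X_G(M)$. Dehn surgery makes this map an isomorphism on tangent spaces (§§4–5). Stokes' theorem on the original tori then shows that the representation extends to no proper thickening of $A$ with the same tangent space (§6).

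## 2. The main construction and its consequences

### 2.1. Standard facts

**Good points.** By Luna's slice theorem [Lu], the good locus of $G^d$ is open and is a principal $G/Z(G)$-bundle over its image in $G^d/\!/G$. Restricting to the closed invariant subscheme $\mathrm{Hom}(\pi,G)$ gives the same statement for $\pi$. Hence $\mathrm{Hom}(\pi,G)\to X_G(\pi)$ is smooth at a good representation, and the tangent space of $X_G(\pi)$ there is $H^1(\pi,\mathfrak g)$.

**Symbols.** For a local ring $B$ with infinite residue field, $K_2(B)$ is the quotient of $B^\times\otimes B^\times$ by the elements $a\otimes(1-a)$ with $a$ and $1-a$ units [vdK, NS]. We write it additively.

**Stokes' theorem.** Let $\langle\ ,\ \rangle$ be the Killing form. Let $Z$ be a compact oriented 3-manifold with a representation $\pi_1Z\to G(k)$. Let $\omega_i$ be the cup product pairing on its $i$-th boundary component. Then
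$$\sum_i\omega_i(w,u)=0\qquad\text{for all } w,u\in H^1(Z,\mathfrak g).\tag{1}$$
On a torus with trivial holonomy and oriented basis $(\mu,\lambda)$,
$$\omega(w,u)=\langle w(\mu),u(\lambda)\rangle-\langle w(\lambda),u(\mu)\rangle .$$

**Matrices.** In $\mathrm{SL}_2$, let $e_+(a)$ and $e_-(a)$ be the upper and lower elementary matrices. For a unit $a$ put
$$s(a)=e_+(a)e_-(-a^{-1})e_+(a),\qquad h(a)=s(a)s(-1)=\mathrm{diag}(a,a^{-1}).$$
Then
$$s(a)\,e_\pm(b)\,s(a)^{-1}=e_\mp(-a^{\mp2}b).\tag{2}$$

### 2.2. The data

Let $f$ be a regular function on a smooth variety $U$, with a critical point $p$. Let $x_1,\dots,x_n$ be étale coordinates vanishing at $p$.

We may assume that the Hessian vanishes at $p$. Indeed, diagonalise it so that exactly the first $r$ entries are nonzero. Near $p$, the subscheme $U'=\{\partial_1f=\dots=\partial_rf=0\}$ is smooth, with coordinates $x_{r+1},\dots,x_n$. We have $d(f|_{U'})=\sum_{i>r}\partial_if\,dx_i$. So $f|_{U'}$ has the same critical scheme and zero Hessian at $p$.

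We treat two cases together.

* **Closed case.** Put $R=\mathcal O_{U,p}$.
* **Knot case.** Here $G=\mathrm{SL}_2$. We are also given a smooth curve $Y$, a closed point $y$, and units $m,l\in\mathcal O_{Y,y}$ such that
$$\{m,l\}=0\text{ in }K_2(\mathcal O_{Y,y}),\qquad m(y)\ne\pm1,\qquad (dm,dl)\neq0\text{ at }y.\tag{3}$$
Put $R=\mathcal O_{U\times Y,(p,y)}$.

In both cases let $\mathfrak n$ be the maximal ideal of $R$, and put
$$I=(\partial_1f,\dots,\partial_nf)\subset\mathfrak n^2,\qquad A=R/I,\qquad B=R/\mathfrak nI,\qquad N=I/\mathfrak nI .$$
Let $\varepsilon_i\in N$ be the class of $\partial_if$. These elements span $N$ over $k$, and $\mathfrak nN=0$. The rings $R$, $B$ and $A$ have the same tangent space $T=\mathrm{Der}_k(B,k)$.

**Theorem 1.** *There are a group $\pi$ and a homomorphism $\rho:\pi\to G(A)$ with the following properties. The reduction $\rho_0:\pi\to G(k)$ is Zariski dense, and the induced map*
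$$\chi:\mathcal O_{X_G(\pi),[\rho_0]}\longrightarrow A$$
*is an isomorphism. In the closed case, $\pi$ is the fundamental group of a hyperbolic integral homology sphere. In the knot case, $\pi$ is the group of a hyperbolic knot in $S^3$, and $\rho$ sends its meridian and longitude to $h(m)$ and $h(l)$.*

### 2.3. Deduction of the results

*Proof of Theorem A.* Theorem 1 gives (1)⇒(3), and (3)⇒(2) is clear.

We recall why (2)⇒(1). Take a Heegaard splitting $M=V_1\cup_\Sigma V_2$. The good locus of $X_G(\Sigma)$ is a smooth symplectic variety [G]. The good loci of the $X_G(V_i)$ are smooth subvarieties of half the dimension, and they are isotropic because $H^2(V_i,k)=0$. Their scheme-theoretic intersection is the good locus of $X_G(M)$. An intersection of two smooth algebraic Lagrangians is Zariski locally a critical locus, by [PTVV, Theorem 2.9] and [BBJ, §6]. ∎

*Proof of the Corollary.* The first statement is immediate. For the second, let $Z\subset\mathbb A^d$ be irreducible of codimension $c$. Choose polynomials $g_1,\dots,g_c$ vanishing on $Z$ whose differentials are independent at its generic point. The critical locus of $\sum g_i^2$ contains $Z$ and equals $Z$ near that generic point. So $Z$ is one of its irreducible components. ∎

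*Proof of Theorem B.* Apply the knot case with $Y=\mathbb A^1$, $y=0$, $l=1$ and $m=2+t$, where $t$ is the coordinate. The choice $f=x^{r+1}$ gives a component of multiplicity $r$. ∎

*Proof of Theorem C.* Consider the pairs $(m,l)$ of eigenvalues of the meridian and longitude on a common eigenvector, over all representations of the knot group. The closure of this set has dimension at most one, and the A-polynomial defines its one-dimensional part [CCGLS].

The necessity of the conditions is known, and we recall the argument. A component $Y$ comes from a representation over a finite extension $F$ of $k(Y)$. If $m=\pm1$, then $l$ is nonconstant, so the meridian is diagonalisable and hence central. The whole representation is then central, which forces $l=1$, a contradiction. So $m\neq\pm1$, and we can diagonalise the peripheral subgroup. The boundary torus bounds, so $2\{m,l\}=0$ in $H_2(\mathrm{SL}(F))=K_2(F)$. By transfer, $\{m,l\}$ is torsion in $K_2(k(Y))$.

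Conversely, suppose that the conditions hold. The group $K_2$ of an algebraically closed field is uniquely divisible [BT]. Hence $\{m,l\}=0$ in $K_2(k(Y'))$ for some smooth curve $Y'$ dominating $Y$. This equation follows from finitely many bilinearity and Steinberg relations. It therefore holds in $K_2(\mathcal O_{Y',y})$ for almost all $y$. Thus (3) holds at a general point of $Y'$. Apply Theorem 1 with $U$ a point. The resulting knot has representations with eigenvalue pairs dense in $Y$. ∎

The rest of the paper proves Theorem 1.

## 3. A relation among tori

**Lemma 2.** *In $K_2(B)$ we have $\sum_{i=1}^n\{1+\varepsilon_i,1+x_i\}=0$.*

*Proof.* We work with schemes essentially of finite type over $k$. Cyclic homology $HC$ is taken over $\mathbb Q$. Since $k$ is algebraic over $\mathbb Q$, differentials over $\mathbb Q$ and over $k$ agree.

For a presheaf of spectra $\mathcal E$, let $\mathcal F_{\mathcal E}$ be the homotopy fibre of $\mathcal E\to\mathbb H_{cdh}(-,\mathcal E)$. We use two results of Cortiñas, Haesemeyer and Weibel.

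* There is a natural isomorphism $\pi_2\mathcal F_K\cong\pi_1\mathcal F_{HC}$ [CHW, Theorem 1.6].
* The Hodge decomposition of $HC$ passes to cdh hypercohomology, and its weight one summand satisfies $\pi_2\mathbb H_{cdh}(-,HC^{(1)})=\mathbb H^0_{cdh}(-,\mathcal O\to\Omega^1)$ [CHW, Proposition 2.1 and Theorem 2.2].

Put $P=\pi_1\mathcal F_{HC}$, and let $P^{(1)}$ be its weight one summand. We obtain natural maps
$$\Phi:P\to K_2,\qquad \Psi:P\to HC_1=HC_1^{(1)}=\Omega^1/d\mathcal O .$$

We first show that $\Psi$ is injective on $P^{(1)}(B)$. There is an exact sequence
$$HC_2^{(1)}(B)\to\mathbb H^0_{cdh}(\mathrm{Spec}\,B,\mathcal O\to\Omega^1)\to P^{(1)}(B)\xrightarrow{\Psi}HC_1(B).$$
Schemes are locally smooth in the cdh topology, so the cdh sheaf $\ker(d:\mathcal O\to\Omega^1)$ is the constant sheaf $k$. As $\mathrm{Spec}\,B$ is connected, the second group is $k$. The group $HC_2^{(1)}(k)=k$ already maps onto it. This proves the injectivity.

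Next let $\Lambda$ be the localisation of $k[x,\varepsilon]/(x\varepsilon,\varepsilon^2)$ at the origin, and let $\Lambda_0=\Lambda/(\varepsilon)$. The map $\Lambda\to\Lambda_0$ splits. Its kernel is nilpotent, so it induces an equivalence on cdh hypercohomology. Therefore $\Phi$ and $\Psi$ map $\ker(P(\Lambda)\to P(\Lambda_0))$ isomorphically onto the corresponding kernels for $K_2$ and $HC_1$. In particular, this kernel lies in $P^{(1)}(\Lambda)$.

The kernel of $\Omega^1_\Lambda\to\Omega^1_{\Lambda_0}$ is spanned over $k$ by $d\varepsilon$ and $\varepsilon\,dx=-x\,d\varepsilon$. Hence there are $\theta\in P^{(1)}(\Lambda)$ and $c\in k$ with
$$\Phi(\theta)=\{1+\varepsilon,1+x\},\qquad\Psi(\theta)=c\,\varepsilon\,dx.$$

Since $\mathfrak nN=0$, there are homomorphisms $\Lambda\to B$ sending $(x,\varepsilon)$ to $(x_i,\varepsilon_i)$. Let $\theta_B\in P^{(1)}(B)$ be the sum of the $n$ images of $\theta$. Then
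$$\Psi(\theta_B)=c\sum_i\varepsilon_i\,dx_i=d(cf)=0\quad\text{in }\Omega^1_B/dB .$$
So $\theta_B=0$. Applying $\Phi$ proves the lemma. ∎

Commuting elements $g,g'$ of a group define a map from the oriented torus to its classifying space. Write $g\star g'\in H_2(-;\mathbb Z)$ for the resulting class. The next lemma is Steinberg's computation (compare [Mi, §9]). We include the proof because we need it in rank one.

**Lemma 3.** *The rule $\{a,b\}\mapsto h(a)\star h(b)$ defines a homomorphism $K_2(B)\to H_2(\mathrm{SL}_2(B);\mathbb Z)$.*

*Proof.* The rule is bilinear. The group $\mathrm{SL}_2(B)$ is generated by elementary matrices and is perfect. Up to sign, $g\star g'$ is the commutator of lifts of $g$ and $g'$ to the universal central extension. So we must show that lifts of $h(a)$ and $h(b)$ commute when $a+b=1$.

Commutators of lifts define a biadditive pairing $c$ on $e_+(B)\cong B$. Conjugation by $h(2)$ gives $c(4a,4b)=c(a,b)$. Since $15$ is invertible in $B$, we get $c=0$. Thus the preimage of $e_+(B)$ is abelian.

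Define $\tilde e_+(a)$ to be the commutator of lifts of $h(2)$ and $e_+(a/3)$. This is a homomorphism lifting $e_+$, and it is equivariant under conjugation by $h(2)$. It is the only such lift, since two differ by a homomorphism $\delta$ with $\delta(4a)=\delta(a)$. Define $\tilde e_-$ in the same way, using $h(2)^{-1}$.

Define $\tilde s(a)$ and $\tilde h(a)$ from $\tilde e_\pm$ by the formulas for $s(a)$ and $h(a)$. By the uniqueness of the lifts, (2) holds with tildes. Conjugating $\tilde s(-1)$ by itself gives $\tilde s(-1)=\tilde e_-(1)\tilde e_+(-1)\tilde e_-(1)$. For units with $a+b=1$ we therefore have
$$\begin{aligned}
\tilde s(a)\tilde s(-1)\tilde s(b)&=\tilde e_+(-a^2)\,\tilde s(a)\,\tilde e_+(-1)\,\tilde s(b)\,\tilde e_+(-b^2)\\
&=\tilde e_+(a-a^2)\,\tilde e_-(-a^{-1}-b^{-1})\,\tilde e_+(b-b^2)=\tilde s(ab).
\end{aligned}$$
Hence $\tilde h(a)\tilde h(b)=\tilde h(ab)$, which is symmetric in $a$ and $b$. ∎

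By Lemmas 2 and 3 and condition (3),
$$\sum_{i=1}^n h(1+\varepsilon_i)\star h(1+x_i)\;+\;h(m)\star h(l)=0,\tag{4}$$
where the last term is omitted in the closed case. Homology commutes with directed unions. So (4) already holds in $H_2(\Gamma_0;\mathbb Z)$ for some finitely generated subgroup $\Gamma_0\subset\mathrm{SL}_2(B)$ containing these matrices.

## 4. A finitely generated group with tangent space $T$

Fix a maximal torus of $G$, with Lie algebra $\mathfrak t$, and a set $\Delta$ of simple roots. For $\alpha\in\Delta$ let $\iota_\alpha:\mathrm{SL}_2\to G$ be a root homomorphism. Put $e_{\pm\alpha}=\iota_\alpha e_\pm$ and $\alpha^\vee=\iota_\alpha h$. Fix $\alpha_0\in\Delta$ and write $\iota=\iota_{\alpha_0}$. In the knot case $\iota$ is the identity.

A bar denotes reduction to $k$. A subgroup $\Gamma\subset G(B)$ acts on $\mathfrak g$ through $G(k)$. Let $D=k[\eta]/(\eta^2)$. Cocycles $u\in Z^1(\Gamma,\mathfrak g)$ correspond to homomorphisms
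$$\sigma:\Gamma\to G(D),\qquad\sigma(\gamma)=(1+\eta\, u(\gamma))\bar\gamma .$$
Changing $u$ by a coboundary conjugates $\sigma$ by an element of $1+\eta\mathfrak g$. A vector $v\in T$ gives a homomorphism $B\to D$, and hence a cocycle $\kappa(v)$.

**Lemma 4.** *There is a subgroup $\Gamma\subset G(B)$ containing $\iota(\Gamma_0)$ such that:*

* **(a)** *$\Gamma$ is finitely generated and perfect, and its image in $G(k)$ is Zariski dense;*
* **(b)** *in the knot case, $\Gamma$ is normally generated by $h(m)$;*
* **(c)** *$B$ is a localisation of the $k$-algebra generated by the traces $\mathrm{tr}\,\mathrm{Ad}(\gamma)$, $\gamma\in\Gamma$;*
* **(d)** *$\kappa:T\to H^1(\Gamma,\mathfrak g)$ is an isomorphism.*

Part (d) is a rigidity statement of Borel–Tits type; compare [R].

*Proof.* **Construction.** Write $B=(k[z_1,\dots,z_d]/\mathfrak b)_{(z)}$. Write the generators of $\Gamma_0$ as products of elementary matrices. Choose a number field $F$ over which $\mathfrak b$ and these elementary matrices are defined, and let $B_F\subset B$ be the corresponding local $F$-algebra.

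Choose a finitely generated subring $S\subset B_F$ containing $1/6$, the $z_j$, a primitive element of $F$, and the entries of those elementary matrices. In the knot case include also $m^{\pm1}$ and $(m^2-1)^{-1}$.

After adding integers to the generators $a_j$ of $S$, we may assume that the $a_j\pm1$ are units of $B_F$. Adjoin their inverses to $S$. Since $4a_j=(a_j+1)^2-(a_j-1)^2$, the ring $S$ is now generated by $4^{\pm1}$, $(a_j+1)^{\pm2}$ and $(a_j-1)^{\pm2}$. Thus $S$ is additively spanned by the squares of a finitely generated group of units. The same is true of $\mathbb Z[1/6]$.

The ring $B_F$ is a localisation of $S$, and derivations vanish on $F$. Hence
$$\mathrm{Der}_{\mathbb Z}(S,k)=\mathrm{Der}_F(B_F,k)=T.\tag{5}$$

Put $S_\alpha=S$ if $\alpha$ lies in the same component of the Dynkin diagram as $\alpha_0$, and $S_\alpha=\mathbb Z[1/6]$ otherwise. Let $\Gamma$ be generated by the groups $e_{\pm\alpha}(S_\alpha)$ for $\alpha\in\Delta$.

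**Parts (a) and (b).** The group $\Gamma$ is generated by the $e_{\pm\alpha}(1)$ and finitely many elements $\alpha^\vee(a)$. The $e_{\pm\alpha}(1)$ generate a dense subgroup of $G$. We have $[h(a),e_\pm(b)]=e_\pm((a^{\pm2}-1)b)$. Taking $a=2$ shows that $\Gamma$ is perfect, and taking $a=m$ gives (b).

**Part (c).** The trace of $\mathrm{Ad}\,\iota(e_+(a)e_-(1))$ is a nonconstant polynomial $Q(a)$ with integer coefficients. Taking finite differences expresses $a$ as a rational linear combination of $1,Q(a),Q(a+1),\dots$. So the algebra of traces contains $S$, and in particular the $z_j$.

**Part (d).** If $\kappa(v)$ is a coboundary, then $v$ kills all traces, so $v=0$ by (c).

For surjectivity, take a cocycle $u$ with associated homomorphism $\sigma$. Choose $\nu$ in the coroot lattice such that the roots take pairwise distinct values on $\nu$. These values are then nonzero. Put $\tau=\nu(2)\in\Gamma$. Since $\mathfrak g=\mathfrak t\oplus(1-\mathrm{Ad}\,\tau)\mathfrak g$, we may assume that $u(\tau)\in\mathfrak t$.

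Let $\beta=\pm\alpha$ with $\alpha\in\Delta$, and write $e_\beta(a)=\exp(aX_\beta)$. For $a\in S_\alpha$ the element $\sigma(e_\beta(a))$ is unipotent. Its logarithm has the form $\bar aX_\beta+\eta Z(a)$, with $Z:S_\alpha\to\mathfrak g$ additive. Put $c=\beta(\tau)$, a power of $2$. The relation $\tau e_\beta(a)\tau^{-1}=e_\beta(ca)$ gives
$$(\mathrm{Ad}\,\tau-c)Z(a)+c\,\bar a\,\beta(u(\tau))X_\beta=0 .$$
The $X_\beta$-component for $a=1$ shows that $\beta(u(\tau))=0$. So $Z(a)$ lies in the $c$-eigenspace of $\mathrm{Ad}\,\tau$, which is $kX_\beta$. Consequently
$$\sigma(e_\beta(a))=e_\beta(\varphi_\beta(a))$$
for an additive map $\varphi_\beta:S_\alpha\to D$ lifting the reduction. After conjugating by an element of $1+\eta\mathfrak t$, we may assume that $\varphi_\alpha(1)=1$ for all $\alpha\in\Delta$.

Fix $\alpha\in\Delta$ and a unit $a\in S_\alpha$. Then $\sigma(\iota_\alpha s(a))=\iota_\alpha(g)$, where
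$$g=e_+(\varphi_\alpha(a))\,e_-(-\varphi_{-\alpha}(a^{-1}))\,e_+(\varphi_\alpha(a)).$$
The kernel of $\iota_\alpha$ lies in $\{\pm1\}$, and signs are detected modulo $\eta$. So (2) gives, in $\mathrm{SL}_2(D)$,
$$g\,e_+(\varphi_\alpha(b))\,g^{-1}=e_-(-\varphi_{-\alpha}(a^{-2}b)).\tag{6}$$
For $b=1$, the upper left entry of (6) gives $g_{11}g_{21}=0$. Since $g_{21}$ is a unit, $g_{11}=1-\varphi_\alpha(a)\varphi_{-\alpha}(a^{-1})$ vanishes. Thus $g=s(\varphi_\alpha(a))$, and so $\sigma(\alpha^\vee(a))=\alpha^\vee(\varphi_\alpha(a))$. For $a=1$, equation (6) gives $\varphi_{-\alpha}=\varphi_\alpha$.

Now let $\alpha,\beta$ be simple roots in the same component, and put $j=\langle\beta,\alpha^\vee\rangle$. Conjugating $e_\beta(b)$ by $\alpha^\vee(a)$ gives
$$\varphi_\beta(a^jb)=\varphi_\alpha(a)^j\varphi_\beta(b).\tag{7}$$
For $\beta=\alpha$ this yields $\varphi_\alpha(a^2b)=\varphi_\alpha(a^2)\varphi_\alpha(b)$. Squares of units span $S_\alpha$, so $\varphi_\alpha$ is a ring homomorphism. That is, $\varphi_\alpha(a)=\bar a+\eta\, v_\alpha(a)$ for a derivation $v_\alpha$.

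For adjacent $\alpha$ and $\beta$, equation (7) with $b=1$ gives $v_\alpha=v_\beta$. Derivations of $\mathbb Z[1/6]$ vanish. By (5), we conclude that $u=\kappa(v_{\alpha_0})$. ∎

From now on we write $h$ for $\iota\circ h$.

## 5. Construction of the manifold

A *model* consists of the following.

* A closed connected oriented 3-manifold $M$.
* A link $L\subset M$ with components $L_1,\dots,L_n$ and, in the knot case, one more component $K=L_0$. Its exterior is denoted $E$.
* A positively oriented basis $(\mu_i,\lambda_i)$ of each boundary torus of $E$, with $\mu_i$ the meridian.
* An epimorphism $\tilde\rho:\pi_1E\to\Gamma$ such that, for suitable base paths,
$$\tilde\rho(\mu_i)=h(1+\varepsilon_i),\quad\tilde\rho(\lambda_i)=h(1+x_i)\qquad(i\ge1),$$
and, in the knot case, $\tilde\rho(\mu_0)=h(m)$ and $\tilde\rho(\lambda_0)=h(l)$.

Let $M^\circ$ be $M$ in the closed case and the exterior of $K$ in the knot case. Put $\pi=\pi_1M^\circ$. This is the quotient of $\pi_1E$ by the normal closure of $\mu_1,\dots,\mu_n$. So $\tilde\rho$ modulo $N$ gives a homomorphism
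$$\rho:\pi\to G(A).$$
The cocycles $\kappa(v)$ descend to $\pi$. By Lemma 4(d) and the surjectivity of $\tilde\rho$, the map $\kappa:T\to H^1(\pi,\mathfrak g)$ is injective.

Call a link in the interior of $E$ *admissible* if each of its components lies in $\ker\tilde\rho$. Any Dehn surgery on an admissible link produces a new model. Indeed, on the complement of the link, $\tilde\rho$ is still surjective and is trivial on the new boundary tori.

**Proposition 5.** *There is a model in which $\kappa:T\to H^1(\pi,\mathfrak g)$ is an isomorphism, and:*

* *in the closed case, $M$ is a hyperbolic integral homology sphere;*
* *in the knot case, $M=S^3$ and $\lambda_0$ is the null-homologous longitude of $K$.*

For knots, Steps 1 and 2 below are in the spirit of Johnson and Livingston [JL].

*Proof.* **Step 1: a model exists.** The oriented bordism group $\Omega_2(B\Gamma)$ equals $H_2(\Gamma;\mathbb Z)$. So the tori in (4) together bound a compact oriented 3-manifold $E$ mapping to $B\Gamma$. (If there are no tori, start with $S^3$.) Connected sums make $E$ connected. Since $\Gamma$ is finitely generated, connected sums with copies of $S^1\times S^2$ make $\pi_1E\to\Gamma$ surjective. Fill the boundary along the curves $\mu_i$ to obtain $M$.

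**Step 2, closed case: making $M$ a homology sphere.** Present $M$ as surgery on a framed link $J\subset S^3$, with linking matrix $Q$. We may assume that $L$ misses the surgery solid tori.

The group $\pi_1(S^3\setminus(J\cup L))$ maps onto the perfect group $\Gamma$. So the kernel of this map surjects onto $H_1(S^3\setminus(J\cup L))$. We can therefore choose an admissible link $J'$ with $\mathrm{lk}(J'_i,J_j)=\delta_{ij}$. Crossing changes between its components preserve these properties and make their mutual linking numbers zero.

Give $J'$ the zero framing. The linking matrix of $J\cup J'$ is $\begin{pmatrix}Q&1\\1&0\end{pmatrix}$, which is unimodular. So surgery on $J'$ turns $M$ into an integral homology sphere.

**Step 2, knot case: making $M=S^3$.** By the Lickorish–Wallace theorem, some framed link $J\subset E$ has the property that surgery on it turns $M$ into $S^3$. Push a component of $J$ along a band and across $K$. This is an isotopy of $J$ in $M$, so it preserves that property. It multiplies the class of the component in $\pi_1E$ by a conjugate of $\mu_0^{\pm1}$, and any such conjugate can be obtained. By Lemma 4(b), finitely many of these moves make $J$ admissible. After surgery, $M=S^3$.

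Since $\Gamma$ is perfect, there is an admissible knot $C$ with $\mathrm{lk}(C,K)=1$. Crossing changes of $C$ with itself make it unknotted in $S^3$. Then $1/q$ surgery on $C$ returns $S^3$ and changes $\mathrm{lk}(\lambda_0,K)$ by $\pm q$. A suitable $q$ makes $\lambda_0$ null-homologous.

**Step 3: removing extra cohomology.** Suppose that $u\in H^1(\pi,\mathfrak g)$ is not in $\kappa(T)$. We lower $\dim H^1(\pi,\mathfrak g)$ while keeping the outcome of Step 2.

In the knot case we first arrange that $u$ restricts to zero on $\partial M^\circ$. Since $m(y)\neq\pm1$, the space $H^1(\partial M^\circ,\mathfrak g)=\mathrm{Hom}(\mathbb Z^2,\mathfrak t)$ is a symplectic plane. By (1), the image of $H^1(\pi,\mathfrak g)$ in it has dimension at most one. The image of $\kappa(T)$ is nonzero because $(dm,dl)\ne0$ at $y$. So it suffices to subtract a suitable $\kappa(v)$ from $u$.

Pull $u$ back to $\pi_1E$ and put $W=\ker\tilde\rho$. The restriction $u|_W$ is a $\pi_1E$-equivariant homomorphism $W\to\mathfrak g$. It is nonzero, since otherwise $u$ would come from $H^1(\Gamma,\mathfrak g)=\kappa(T)$.

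By Zariski density, $\mathfrak g$ has no nonzero invariant vectors. Hence $u([\pi_1E,W])$ is a nonzero invariant additive subgroup of $\mathfrak g$. Its span is an ideal, on which the Killing form is nondegenerate. By polarisation there is $\gamma\in[\pi_1E,W]$ with
$$\langle u(\gamma),u(\gamma)\rangle\ne0 .$$

Represent $\gamma$ by a knot $C\subset E$. It is admissible. In the knot case $\mathrm{lk}(C,K)=0$, and we make $C$ unknotted in $S^3$ by crossing changes. In both cases, $1/q$ surgery on $C$ preserves the outcome of Step 2.

Let $Z$ be the exterior of $C$ in $M^\circ$. Let $\mu_C,\lambda_C$ be the meridian and preferred longitude of $C$. Both act trivially on $\mathfrak g$, so we have linear maps
$$a,b:H^1(Z,\mathfrak g)\to\mathfrak g,\qquad a(w)=w(\mu_C),\quad b(w)=w(\lambda_C).$$
The group $\pi_q$ obtained from $1/q$ surgery satisfies
$$H^1(\pi_q,\mathfrak g)=\ker(a+qb).\tag{8}$$

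We have $a(u)=0$, and $u$ restricts to zero on $\partial M^\circ$. So (1) gives $\langle a(w),b(u)\rangle=0$ for all $w$. But $b(u)$ is conjugate to $u(\gamma)$, so $\langle b(u),b(u)\rangle\neq0$. Therefore $b(u)\notin\mathrm{im}\,a$.

Choose $w_1,\dots,w_r$ whose images under $a$ form a basis of $\mathrm{im}\,a$. The vectors
$$(a+qb)w_1,\ \dots,\ (a+qb)w_r,\ b(u)$$
are independent for $q=0$, and hence for all but finitely many $q$. Also $(a+qb)u=q\,b(u)$. So $\mathrm{rank}(a+qb)>\mathrm{rank}\,a$ for almost all integers $q$, and by (8) the surgery lowers $\dim H^1$.

After finitely many repetitions, $\kappa$ is an isomorphism. This completes the knot case.

**Step 4, closed case: hyperbolicity.** By Myers' theorem [My] and Thurston's hyperbolisation theorem, every closed orientable 3-manifold contains a null-homotopic knot with hyperbolic complement; see [BW]. Take such a knot $C\subset M$, disjoint from $L$.

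Its class in $\pi_1E$ is a product of conjugates of the $\mu_i^{\pm1}$. Pushing $C$ across $L$, as in Step 2, makes it null-homotopic in $E$ and hence admissible. This does not change its isotopy class in $M$.

For almost all $q$, the $1/q$ surgery on $C$ is a hyperbolic homology sphere, by the hyperbolic Dehn surgery theorem [Th]. Formula (8) applies to $C$, and $\mathrm{rank}(a+qb)\ge\mathrm{rank}\,a$ for almost all $q$. So $\dim H^1$ does not increase. Since $\kappa$ is injective in every model, it remains an isomorphism. ∎

## 6. The local ring: proof of Theorem 1

Take the model of Proposition 5. By Lemma 4(a), $\rho_0$ is Zariski dense, and hence good. Put $\mathcal O=\mathcal O_{X_G(\pi),[\rho_0]}$.

**Surjectivity.** The local homomorphism $\chi:\mathcal O\to A$ has all the traces $\mathrm{tr}\,\mathrm{Ad}\,\rho(\gamma)$ in its image. So it is surjective by Lemma 4(c).

**Injectivity.** The tangent map of $\chi$ is $\kappa$, which is an isomorphism. Pass to completions. Since $\hat R$ is a power series ring, the map $\hat R\to\hat A$ lifts to a map $\hat R\to\hat{\mathcal O}$. The lift is an isomorphism on cotangent spaces, so it is surjective. Thus
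$$\hat{\mathcal O}=\hat R/\mathfrak a\quad\text{with}\quad\mathfrak a\subset I\hat R .$$
We must show that $\mathfrak a=I\hat R$.

Suppose not. By Nakayama's lemma, the image of $\mathfrak a$ in $I\hat R/\mathfrak nI\hat R=N$ is a proper subspace. Choose a nonzero linear form $\xi:N\to k$ vanishing on it, and put $A'=\hat B/\ker\xi$.

The kernel of $A'\to\hat A$ is a line $k\eta$ annihilated by $\mathfrak n$. We normalise $\eta$ so that $\varepsilon_i$ maps to $\xi(\varepsilon_i)\eta$. By construction, $\hat{\mathcal O}\to\hat A$ lifts to $A'$. The map $\mathrm{Hom}(\pi,G)\to X_G(\pi)$ is smooth at $\rho_0$. So $\rho$, viewed over $\hat A$, lifts to a homomorphism
$$\rho':\pi\to G(A').$$

Now $\tilde\rho$ and $\rho'$ both define homomorphisms $\pi_1E\to G(A')$, and they agree modulo $\eta$. Hence
$$\tilde\rho(\gamma)=(1+\eta\,w(\gamma))\,\rho'(\gamma)$$
for a cocycle $w\in Z^1(\pi_1E,\mathfrak g)$. Let $H\in\mathfrak g$ be the derivative of $h$ at $1$. It is a coroot vector, so $\langle H,H\rangle\neq0$. For $i\geq1$ we have $\rho'(\mu_i)=1$, and therefore
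$$w(\mu_i)=\xi(\varepsilon_i)H .$$

Let $v_j\in T$ be the vector $\partial/\partial x_j$, and put $u_j=\kappa(v_j)$. Since $I\subset\mathfrak n^2$, we have $v_j(\varepsilon_i)=0$. So for $i\ge1$,
$$u_j(\mu_i)=0,\qquad u_j(\lambda_i)=\delta_{ij}H .$$
In the knot case $u_j$ also vanishes on $\mu_0$ and $\lambda_0$, because $m$ and $l$ are pulled back from $Y$.

The representation $\rho_0$ is trivial on the boundary tori with $i\geq1$. Applying (1) on $E$ gives
$$0=\sum_i\omega_i(w,u_j)=\xi(\varepsilon_j)\langle H,H\rangle\qquad\text{for every }j.$$
The $\varepsilon_j$ span $N$, so $\xi=0$, a contradiction.

Hence $\chi$ is an isomorphism on completions. It is therefore injective, and so an isomorphism. This proves the closed case. It also proves the knot case, except for hyperbolicity.

**Hyperbolicity of the knot.** We use Kawauchi's imitation theory. Every knot $K\subset S^3$ has an almost identical imitation $K^*\subset S^3$ with hyperbolic exterior [Ka2]. The imitation map is a diffeomorphism between tubular neighbourhoods of the knots. On exteriors it induces an epimorphism $\pi^*\to\pi$ of knot groups with perfect kernel [Ka1]. In particular, it preserves the meridian and longitude.

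For a local Artin $k$-algebra $\Lambda$, the kernel of $G(\Lambda)\to G(k)$ is nilpotent. A perfect group maps trivially to it. So every deformation over $\Lambda$ of the composite $\pi^*\to\pi\to G(k)$ factors through $\pi$.

The closed embedding $\mathrm{Hom}(\pi,G)\to\mathrm{Hom}(\pi^*,G)$ is therefore an isomorphism near $\rho_0$. By §2.1, the same holds for the character schemes. Replace $K$ by $K^*$ and $\rho$ by its pullback. Orient $S^3$ so that $(\mu_0,\lambda_0)$ is a standard meridian–longitude pair. This completes the proof of Theorem 1. ∎

## References

* [BT] H. Bass, J. Tate, *The Milnor ring of a global field*, in Lecture Notes in Math. 342, Springer, 1973.
* [BHK] H. Boden, C. Herald, P. Kirk, *Examples of homology 3-spheres whose Chern–Simons function is not Morse–Bott*, preprint.
* [BW] M. Boileau, S. Wang, *Non-zero degree maps and surface bundles over $S^1$*, J. Differential Geom. 43 (1996).
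* [BE] G. Borot, B. Eynard, *All-order asymptotics of hyperbolic knot invariants from non-perturbative topological recursion of A-polynomials*, arXiv:1205.2261.
* [BBJ] C. Brav, V. Bussi, D. Joyce, *A Darboux theorem for derived schemes with shifted symplectic structure*, J. Amer. Math. Soc. 32 (2019).
* [CPY] P. Choi, J. Porti, S. Yoon, *Knots with large character varieties*, arXiv:2602.00976.
* [CCGLS] D. Cooper, M. Culler, H. Gillet, D. Long, P. Shalen, *Plane curves associated to character varieties of 3-manifolds*, Invent. Math. 118 (1994).
* [CHW] G. Cortiñas, C. Haesemeyer, C. Weibel, *K-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst*, J. Amer. Math. Soc. 21 (2008).
* [D] R. Detcherry, *Small Seifert 3-manifolds with non-reduced $\mathrm{SL}_2(\mathbb C)$-character scheme*, arXiv:2602.08760.
* [G] W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. 54 (1984).
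* [HP] M. Heusener, J. Porti, *The scheme of characters in $\mathrm{SL}_2$*, Trans. Amer. Math. Soc. 376 (2023).
* [HWW] N.-K. Ho, G. Wilkin, S. Wu, *Conditions of smoothness of moduli spaces of flat connections and of character varieties*, arXiv preprint, 2016.
* [JL] D. Johnson, C. Livingston, *Peripherally specified homomorphs of knot groups*, Trans. Amer. Math. Soc. 311 (1989).
* [KM] M. Kapovich, J. Millson, *On representation varieties of 3-manifold groups*, Geom. Topol. 21 (2017).
* [Ka1] A. Kawauchi, *An imitation theory of manifolds*, Osaka J. Math. 26 (1989), 447–464.
* [Ka2] A. Kawauchi, *Almost identical imitations of (3,1)-dimensional manifold pairs*, Osaka J. Math. 26 (1989), 743–758.
* [LT] T. Lê, A. Tran, *On the AJ conjecture for knots*, arXiv:1111.5258.
* [Lu] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).
* [Mi] J. Milnor, *Introduction to algebraic K-theory*, Princeton University Press, 1971.
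* [My] R. Myers, *Excellent 1-manifolds in compact 3-manifolds*, Topology Appl. 49 (1993).
* [NS] Yu. Nesterenko, A. Suslin, *Homology of the general linear group over a local ring, and Milnor's K-theory*, Math. USSR-Izv. 34 (1990).
* [PTVV] T. Pantev, B. Toën, M. Vaquié, G. Vezzosi, *Shifted symplectic structures*, Publ. Math. IHÉS 117 (2013).
* [R] I. Rapinchuk, *Linear representations of Chevalley groups over commutative rings*, Proc. London Math. Soc. 102 (2011).
* [Th] W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes.
* [vdK] W. van der Kallen, *The $K_2$ of rings with many units*, Ann. Sci. École Norm. Sup. 10 (1977).
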